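\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\dc}{\dim_{\mathrm{ct}}}
\newcommand{\QT}{\operatorname{QT}}
\newcommand{\her}{\operatorname{her}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\theenumi}{\roman{enumi}}
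\numberwithin{equation}{section}

\title[Nuclear dimension, crossed products and coactions]
{Nuclear dimension of crossed products by arbitrary automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L55; Secondary: 46L05, 46L35}
\keywords{$C^*$-algebra, coaction, crossed product, Jiang--Su algebra, $k$-graph, nuclear dimension}

\begin{document}

\begin{abstract}
Fix a separable $C^*$-algebra $A$ of finite nuclear dimension. We prove that the crossed product of $A$ by any automorphism, or by any action of a finite group, has finite nuclear dimension, with a bound depending only on the nuclear dimension of $A$. We assume neither simplicity of $A$ nor any form of freeness of the action.

The same conclusion follows for twisted crossed products by elementary amenable groups of finite Hirsch length, and for algebras carrying a coaction of such a group with fixed-point algebra $A$. We then apply this to Cuntz--Pimsner algebras and to towers of coverings of $k$-graphs.
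\end{abstract}

\maketitle

\section{Introduction}

In this article we show that finite nuclear dimension passes to every crossed product by the integers. This gives a single explanation for the regularity of many algebras built from groups, correspondences and higher-rank graphs.

Our starting point is the work of Pask, Quigg and Sims \cite{PQS}, who describe the $C^*$-algebra of a tower of finite coverings of a $k$-graph as a crossed product by a coaction of a profinite group. Their basic example is a Bunce--Deddens algebra. To bring such algebras within reach of classification in general, one must know that they have finite nuclear dimension. They are limits of $k$-graph algebras, and each of these is stably a crossed product of an AF algebra by $\Z^k$. So the underlying question is the one raised by Winter and Zacharias in \cite[Problem~9.4]{WZ}: when does $A\rtimes_\alpha\Z$ have finite nuclear dimension?

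Earlier answers restrict either the action or the algebra. The results of \cite{HWZ} require $\alpha$ to have finite Rokhlin dimension. Hirshberg and Wu \cite{HW1,HW2} removed all freeness assumptions for commutative $A$, and Eckhardt and Wu \cite{EW} treated twisted group algebras of virtually polycyclic groups. For simple, unital, nuclear $A$ absorbing the Jiang--Su algebra $\ZZ$, recent work of OpenAI \cite{OA1} and Gardella \cite{Ga} shows that crossed products by amenable actions absorb $\ZZ$. Evington, Faurot and Schafhauser \cite{EFS} have shown that graph algebras have nuclear dimension at most two; finiteness for simple $2$-graph algebras is recorded as open in \cite{aHW}.

In Theorem~\ref{thm:main} we show that no restriction is needed. There is a universal constant $C$ such that
\[
\dn(A\rtimes_\alpha\Z)\le C(\dn A+1)^2
\]
for every separable $A$ and every automorphism $\alpha$. For finite groups we obtain a bound independent of the group. The proof uses two theorems from the recent preprints \cite{OA2,OA3}. They do not involve group actions, and we state them with the rest of our background material in Section~\ref{sec:prelims}.

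The difficulty is that type~I behaviour and $\ZZ$-stable behaviour may be interlaced throughout the ideal structure of $A$. Finite nuclear dimension provides noncommuting, approximately central elements away from a compact set of type~I states. In Section~\ref{sec:powers} we show that sufficiently many commuting families of such elements produce an approximately invariant copy of $\ZZ$. In Section~\ref{sec:cells} we approximate the crossed product near the exceptional states, separating short from long orbits as in \cite{HW1}. Each new family creates new exceptional states, and the number of families is unbounded. In Section~\ref{sec:levels} we combine all the resulting approximations using a bounded number of colours, by means of two general lemmas from Section~\ref{sec:main}.

We finish in Section~\ref{sec:coactions} with applications. We treat all countable elementary amenable groups of finite Hirsch length; for group algebras this establishes the sufficiency of finite Hirsch length conjectured in \cite{EW}. Nonabelian duality then gives the corresponding theorem for coactions, and we return to the towers of \cite{PQS}.

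\section{Preliminaries}\label{sec:prelims}

All tensor products are maximal. We write $\her(a):=\overline{aBa}$ for $a\in B_+$, and put $B_\infty:=\ell^\infty(B)/c_0(B)$ and $B^c:=B_\infty\cap B'$. Suppose that countably many norm conditions on bounded variables can be solved in $B_\infty$ with errors tending to zero. Taking a sufficiently late coordinate of each approximate solution then gives an exact solution; we call this a \emph{diagonal argument}. For classical dimension theory we refer to \cite{En}.

\subsection{Nuclear dimension}
Order zero maps are completely positive and contractive (c.p.c.). They correspond to homomorphisms on the cone over the domain, and on a unital domain have the form $\phi=\phi(1)\pi$ for a homomorphism $\pi$ into the bidual which commutes with $\phi(1)$ \cite{WZ0}. Order zero maps on a fixed finite-dimensional algebra lift along quotient maps, and approximately order zero maps on it are close to exact ones.

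A map $B\to B$ is \emph{$m$-coloured} if it is a sum of $m$ maps $\phi\circ\psi$, where $\psi$ is completely positive with values in a finite-dimensional algebra and $\phi$ has order zero. Rescaling on each matrix summand shows that a unital $B$ has $\dn B<m$ if and only if its identity map is a pointwise limit of $m$-coloured maps. Nuclear dimension does not increase under quotients, hereditary subalgebras, stabilisation, unitisation or direct limits, and its finiteness passes to extensions \cite[Section~2]{WZ}.

For separable unital $B$, we say that a positive $h\in B^c$ \emph{has $m$ colours} if there are $m$-coloured maps $\Phi_k$ with $(\Phi_k(b))_k=hb$ for all $b\in B$. This holds whenever $b\mapsto hb$ is a completely positive map into an algebra of nuclear dimension less than $m$ followed by an order zero map: insert approximations of that algebra, and lift the order zero maps.

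We write $\dc A$ for the supremum of the dimensions of the spectra of the continuous-trace subquotients of a separable algebra $A$, taken to be $0$ if there are none. Then $\dc A\le\dn A$, and $\dc$ is invariant under stable isomorphism. By the countable sum theorem, $\dc A=\max\{\dc J,\dc A/J\}$ for each ideal $J$.

\begin{thm}[\cite{OA2,OA3}]\label{thm:OA}
\begin{enumerate}
\item If $B$ is separable and nuclear, then $\dn(B\otimes\ZZ)\le1$.
\item If $D$ is unital and has no characters, then the dimension drop algebra $I(2,3)$ maps unitally into $D^{\otimes m}$ for some $m$.
\end{enumerate}
\end{thm}

By \cite[Theorem~1.1]{DT}, in case (ii) there is a unital homomorphism $\ZZ\to D^{\otimes\infty}$.

\subsection{Actions and order zero maps}
Until Section~\ref{sec:coactions}, $G$ is finite or is $\Z$, and $G_0$ denotes $G$ or $\{-1,0,1\}$ respectively. We write $G_0^j$ for the set of $j$-fold products from $G_0$. All actions are denoted $\alpha$, and tensor products carry diagonal actions. An element or map $x$ is \emph{$\eps$-invariant} if $\|\alpha_t(x)-x\|\le\eps$ for $t\in G_0$. For each $\eps>0$ there is a nonempty finite $S\subset G$, namely $G$ or a long interval, such that
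\begin{equation}\label{eq:S}
|tS\mathbin\triangle S|\le\eps(|S|/2)^{1/2}\quad\text{for }t\in G_0.
\end{equation}
Every invariant ideal has an approximate unit which is quasicentral and asymptotically invariant \cite[Lemma~1.4]{Kas}; we call it \emph{adapted}. The next two lemmas are of a familiar kind; for the second, compare \cite[Section~5]{HWZ}.

\begin{lem}\label{lem:lift}
Let $J$ be an invariant ideal of a $G$-algebra $B$, and let $F$ be finite-dimensional. Each order zero map $F\to(B/J)^G$ has an $\eps$-invariant order zero lift for every $\eps>0$.
\end{lem}
\begin{proof}
Take a c.p.c.\ lift $\phi$ and an adapted approximate unit $(e_\lambda)$. Let $B_1$ consist of the bounded nets in $B$ which are constant modulo $J$. The maps $(1-e_\lambda)^{1/2}\phi(\cdot)(1-e_\lambda)^{1/2}$ define an invariant order zero map into the quotient of $B_1$ by the null nets. Lift it to an order zero map into $B_1$ and take a late coordinate.
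\end{proof}

\begin{lem}\label{lem:join}
Let $\phi_1,\dots,\phi_N$ be order zero maps on $M_n$ whose ranges commute and generate $B$. There is an order zero map $\psi:M_n\to B$, their \emph{join}, with $1-\psi(1)=\prod_i(1-\phi_i(1))$ and $\phi_i(e_{11})\precsim\psi(e_{11})$ in $B$ for all $i$.
\end{lem}
\begin{proof}
By induction it suffices to treat the universal case with $N=2$. Then $B$ consists of the continuous $\xi:[0,1]^2\to M_n\otimes M_n$ with $\xi(s,0)\in M_n\otimes1$, $\xi(0,t)\in1\otimes M_n$ and $\xi(0,0)=0$. Let $(u_r)$ be a unitary path from $u_0=1$ to the flip $u_1$, write $u=u_{t/(s+t)}$, and put $\psi(a)=(s+t-st)u(a\otimes1)u^*$. The elements $x_1=s^{1/2}u(e_{11}\otimes1)$ and $x_2=t^{1/2}uu_1^*(1\otimes e_{11})$ of $B$ satisfy $x_i^*x_i=\phi_i(e_{11})$ and $x_ix_i^*\le\psi(e_{11})$.
\end{proof}

\subsection{Quasitraces and comparison}
For unital $B$, let $\QT(B)$ be the compact convex set, possibly empty, of normalised $2$-quasitraces \cite{BH,Ha}. Each $\tau\in\QT(B)$ preserves order, is linear on commutative subalgebras, and factors through the quotient by the ideal on which $\|x\|_\tau:=\tau(x^*x)^{1/2}$ vanishes. The only quasitrace on $\ZZ$ is its trace $\tau_\ZZ$. If $\tau\in\QT(B_1\otimes B_2)$ is extremal, then
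\begin{equation}\label{eq:product}
\tau(a\otimes b)=\tau(a\otimes1)\tau(1\otimes b)\quad\text{for }a,b\ge0.
\end{equation}
Indeed, the associated $AW^*$-completion is a finite factor \cite[Section~4]{Ha}. The commutant of $B_2$ in it is also a finite factor, because its centre commutes with both $B_1$ and $B_2$. It therefore has a unique quasitrace, of which $x\mapsto\tau(xb)$ is a multiple.

We need two facts about Cuntz comparison. If $a\precsim b$, then for all small $\delta>0$ there is $r$ with
\begin{equation}\label{eq:cuntz}
r^*r=2(a-\tfrac12)_+\quad\text{and}\quad rr^*\in\her((b-\delta)_+)
\end{equation}
\cite[Proposition~2.4]{R1}. If $B$ is unital and $\ZZ$-stable, $b$ is full, and the dimension functions satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in\QT(B)$, then $a\precsim b$; this is \cite[Corollary~4.7]{R2} applied to the cut-downs of $a$, together with \cite{BH}.

\section{Nuclear dimension of crossed products}\label{sec:main}

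In this section we state our main theorem, and prove the two lemmas which control the number of colours in its proof.

\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. Let $A$ be a separable $C^*$-algebra with $\dn A=d<\infty$, and let $\alpha$ be an action of $G$ on $A$.
\begin{enumerate}
\item If $G=\Z$, then $\dn(A\rtimes_\alpha G)\le C(d+1)^2$.
\item If $G$ is finite, then $\dn(A\rtimes_\alpha G)\le8\dc A+12\le8d+12$.
\end{enumerate}
\end{thm}

We will approximate the crossed product on two overlapping pieces by unrelated methods. The first lemma says that the two approximations need not be compatible on the overlap.

\begin{lem}\label{lem:glue}
Let $B$ be separable, unital and nuclear. Suppose that $g_1,g_2\in B^c$ are positive contractions having $m_1$ and $m_2$ colours, and that $(1-g_1)(1-g_2)=0$. Then $\dn B\le2(m_1+m_2)$.
\end{lem}
\begin{proof}
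Put $m=m_1+m_2$, and let $\CC_r$ be the pointwise closure of the set of $r$-coloured maps. We claim that $\CC_{2r}\subset\CC_{r+m}$. For $i=1,2$ let $\Psi_i=\sum_{l=1}^r\phi_{i,l}\psi_{i,l}$ be $r$-coloured. In $B_\infty$ we have
\[
\Psi_1+\Psi_2=g_1\Psi_1+g_2\Psi_2+\sum_{l=1}^r\big((1-g_1)\phi_{1,l}\psi_{1,l}+(1-g_2)\phi_{2,l}\psi_{2,l}\big).
\]
If the $m_i$-coloured maps $\Phi_{i,k}$ represent multiplication by $g_i$, then the $m_i$-coloured maps $\Phi_{i,k}\circ\Psi_i$ represent $g_i\Psi_i$. For each $l$, the map $(y_1,y_2)\mapsto(1-g_1)\phi_{1,l}(y_1)+(1-g_2)\phi_{2,l}(y_2)$ has order zero, so it lifts to a sequence of order zero maps into $B$. This proves the claim.

Since $\lceil R/2\rceil+m<R$ for $R\ge2m+2$, every $\CC_R$ is contained in $\CC_{2m+1}$. By \cite[Theorem~1.4]{HKW}, the identity map of a nuclear $C^*$-algebra lies in the closure of $\bigcup_R\CC_R$.
\end{proof}

By a \emph{complex} we mean a unital one-dimensional noncommutative CW complex, that is, an algebra
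\[
\{(y,\xi)\in F_0\oplus C([0,1],F_1):\xi(0)=\partial_0(y),\ \xi(1)=\partial_1(y)\}
\]
with $F_0,F_1$ finite-dimensional and $\partial_0,\partial_1$ unital homomorphisms. Complexes are semiprojective \cite{ELP} and have nuclear dimension at most one \cite{Wi}. Given a set $\GG\subset B$ of self-adjoint elements, we call an order zero map $\phi:F\to B$ \emph{$(\GG,\delta)$-normalised} if for each $x\in\GG$ there is $y=y^*\in F$ with $\|x\phi(1)-\phi(y)\|<\delta$. The second lemma lets us add any number of such maps, one after another, to a single complex.

\begin{lem}\label{lem:attach}
Let $\iota:Q\to B$ be a unital homomorphism from a complex, let $\HH\subset Q$ be finite, and let $\eps>0$. There are a finite set $\GG\subset\iota(Q)$ of self-adjoint elements and $\delta>0$ as follows. If $F$ is finite-dimensional and $\phi:F\to B$ is $(\GG,\delta)$-normalised, then there are a complex $Q'\supset Q$, a unital homomorphism $\iota':Q'\to B$ within $\eps$ of $\iota$ on $\HH$, and a c.p.c.\ map $\phi':F\to Q'$ with $\|\iota'\phi'-\phi\|\le\eps$.
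\end{lem}
\begin{proof}
By semiprojectivity, choose $\GG$ and $\delta$ so that whenever $\GG$ lies within $2\delta/\eps$ of a unital subalgebra $N\subset B$, some unital homomorphism $Q\to N$ is within $\eps$ of $\iota$ on $\HH$.

Write $\phi=h\pi$ with $h=\phi(1)$, put $\phi_0=(h-\eps)_+\pi$, and let $F'$ be the sum of the simple summands of $F$ on which $\phi_0\ne0$. Let $N$ consist of those $b\in B$ for which there is $\rho(b)\in F'$ with
\[
b\phi_0(y)=\phi_0(\rho(b)y)\quad\text{and}\quad\phi_0(y)b=\phi_0(y\rho(b))\quad\text{for all }y\in F'.
\]
Then $N$ is a unital $C^*$-algebra and $\rho$ is a homomorphism. For $x\in\GG$, choose $y=y^*$ with $\|(x-\pi(y))h\|<\delta$. With $k=\min(h/\eps,1)$, the element
\[
(1-k)x(1-k)+(2k-k^2)\pi(y)=\pi(y)+(1-k)(x-\pi(y))(1-k)
\]
belongs to $N$ and is within $2\delta/\eps$ of $x$. So we obtain $\iota_1:Q\to N$ close to $\iota$ on $\HH$. Put
\[
Q'=\{(x,\xi)\in Q\oplus C([0,1],F'):\xi(0)=\rho\iota_1(x)\},
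\]
and embed $Q$ in $Q'$ using constant functions. The map $\rho\iota_1$ factors through finitely many irreducible representations, and subdividing the interval at the corresponding points exhibits $Q'$ as a complex. Let $\tilde\phi_0$ be the homomorphism on $C_0((0,1],F')$ corresponding to $\phi_0$. By definition of $N$, the formula $\iota'(x,\xi)=\iota_1(x)+\tilde\phi_0(\xi-\xi(0))$ defines a homomorphism. Finally, $\phi'(y)=(0,t\mapsto ty1_{F'})$ satisfies $\iota'\phi'=\phi_0$.
\end{proof}

\section{Tensor powers}\label{sec:powers}

We write $a^{(i)}$ for the copy of $a$ in the $i$th factor of a tensor power.

\begin{thm}\label{thm:powers}
Let $D$ be a separable unital $G$-algebra, and let $f\in D^G$ be a positive contraction. Suppose that $f\le\sum_{i=1}^mz_i^*z_i$ for some contractions $z_i\in D$ with $z_i^2=0$. Then there are c.p.c.\ maps $\zeta_k:\ZZ\to D^{\otimes M_k}$ which are asymptotically order zero and pointwise asymptotically invariant, and satisfy $\|(1-\zeta_k(1))f^{\otimes M_k}\|\to0$.
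\end{thm}

We first treat an algebra which already contains $\ZZ$, though not invariantly.

\begin{ntn}\label{ntn:E}
Until the proof of Theorem~\ref{thm:powers}, $E$ is the infinite tensor power of a nonzero separable unital $G$-algebra without characters. We identify tensor powers of $E$ equivariantly with $E$ when convenient. By Theorem~\ref{thm:OA}(ii) and \cite[Theorem~2.2]{TW}, we may fix a non-equivariant isomorphism $E\cong E\otimes\ZZ$. In $E^{\otimes N}$ we write
\[
\bar a=N^{-1}\textstyle\sum_ia^{(i)},\qquad\text{and}\qquad W(a)=(e^{ia/\sqrt N})^{\otimes N}\ \text{ if }a=a^*.
\]
Let $V$ be the real span of those self-adjoint elements of $E$ on which all quasitraces vanish.
\end{ntn}

The use of a central limit theorem to produce invariant Haar unitaries is due, for traces, to \cite{OA1}. Since $E$ need not be exact we must allow quasitraces, and for this we use the Weyl operators $W(a)$ of \cite{GVV}.

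\begin{lem}\label{lem:clt}
Let $N_k\to\infty$ and $\tau_k\in\QT(E^{\otimes N_k})$. Let $\tau$ be their limit on $\prod_kE^{\otimes N_k}$ along a free ultrafilter, and let $\pi$ be the quotient map by its null ideal.
\begin{enumerate}
\item The formula $\sigma(a)=\tau(\bar a)$ defines a tracial state on $E$.
\item Suppose that the $\tau_k$ are extremal. Then $\pi(\bar a)=\sigma(a)1$, the map $\pi W$ is a representation of the additive group of self-adjoint elements, and $\tau(W(a))=e^{-\sigma(a^2)/2}$ for $a\in V$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Since $\|[\bar a,\bar b]\|\le2\|a\|\|b\|/N$, the $\pi(\bar a)$ generate a commutative algebra, so $\sigma$ is linear. It is tracial because $\tau_k(\bar a)=N_k^{-1}\sum_i\tau_k(a^{(i)})$ for $a=a^*$.

(ii) Let $a=a^*$. By \eqref{eq:product}, the $a^{(i)}$ are independent under $\tau_k$. So the variance of $\bar a$ tends to zero, and $\pi(\bar a)=\sigma(a)1$. Taylor expansion in each factor gives
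\[
W(a)W(b)=W(a+b)\exp(-\tfrac12\overline{[a,b]})+O(N^{-1/2}),
\]
and $\sigma([a,b])=0$, so $\pi W$ is a representation.

Now let $a\in V$. All traces vanish on $a$. Applying (i) to subfamilies of the factors therefore shows that, for each $\gamma>0$, the number of $i$ with $|\tau_k(a^{(i)})|>\gamma$ is bounded in $k$. Hence the average variance of the $a^{(i)}$ has limit $\sigma(a^2)$, and independence gives
\[
\tau(W(sa))=\chi_a(s)e^{-s^2\sigma(a^2)/2},\qquad\chi_a(s):=\lim_k\exp\big(isN_k^{1/2}\tau_k(\bar a)\big).
\]
Each $\chi_a:\R\to\T$ is a homomorphism, and $\chi_a=1$ if all quasitraces vanish on $a$. Suppose that $\chi_a=\chi_b=1$. As $\tau$ is a state on the commutative algebra generated by $\pi W$, the Cauchy--Schwarz inequality and the identity $uv-1=(u-1)+(v-1)+(u-1)(v-1)$ give $\tau(W(sa+sb))=1+O(s^2)$. Thus $\chi_{a+b}(s)=\chi_{a+b}(s/j)^j\to1$ as $j\to\infty$. So $\chi_a=1$ for all $a\in V$.
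\end{proof}

\begin{lem}\label{lem:select}
Fix $\eps>0$ and $\lambda_1,\dots,\lambda_L>0$ with sum $1$. Each of the following conditions is satisfied by some pairwise orthogonal, $\eps$-invariant positive contractions $h_1,\dots,h_L\in E$:
\begin{enumerate}
\item $\tau(h_l)\ge(1-\eps)\lambda_l$ for all $l$ and all $\tau\in\QT(E)$;
\item $\|\pi(h_l)\|\ge1/2$ for all $l$ and all nonzero representations $\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Fix an integer $R\ge2$, put $\eta=R^{-3}$, and choose $S$ as in \eqref{eq:S} for $\eta$. Take $x=x^*\in\ZZ\subset E$ with $\tau_\ZZ(x)=0$ and $\tau_\ZZ(x^2)=1$, take $M>2|S|$, and put
\[
w=\textstyle\binom M2^{-1/2}\sum_{i<j}x^{(i)}x^{(j)}\in E^{\otimes M}\cong E,\qquad y=\sum_{g\in S}\alpha_g(w).
\]
Each $\alpha_g(w)$ has trace zero in a unital copy of $\ZZ$, so $y\in V$. An extremal trace $\sigma$ on $E^{\otimes M}$ is a product, so $\sigma(\alpha_g(w)\alpha_h(w))=\binom M2^{-1}\sum_{i<j}r_ir_j$ with $r_i\in[-1,1]$. This is at least $-1/(M-1)$, and equals $1$ if $g=h$. Hence every trace $\sigma$ satisfies
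\[
\|y\|_\sigma^2\ge|S|/2\quad\text{and}\quad\|\alpha_t(y)-y\|_\sigma\le\eta\|y\|_\sigma\quad\text{for }t\in G_0.
\]
Choose a finite partition of unity $(\chi_l)$ on $[0,\|y\|^2]$ and real numbers $s_l$ such that $|s_lv^{1/2}-R|\le R\eta$ whenever $v\ge|S|/2$ and $\chi_l(v)\ne0$. Define contractions
\[
U=\sum_l\chi_l(\overline{y^2})^{1/2}\,W(s_ly)\,\chi_l(\overline{y^2})^{1/2}\in E^{\otimes N}.
\]
In the situation of Lemma~\ref{lem:clt}(ii), $\pi(U)=\sum_l\chi_l(\sigma(y^2))\pi W(s_ly)$, and likewise for $\alpha_t(U)$ with $\alpha_t(y)$ in place of $y$. Also $\|W(a)-W(b)\|_\tau\le\|a-b\|_\sigma$ for $a,b\in V$. So $W_0=W(Ry/\|y\|_\sigma)$ satisfies
\[
\|U-W_0\|_\tau\le R\eta,\qquad\|\alpha_t(U)-W_0\|_\tau\le3R\eta,\qquad\tau(W_0^j)=e^{-j^2R^2/2}.
\]
Since the $N_k$ and $\tau_k$ were arbitrary, for large $N$ every extremal $\tau\in\QT(E^{\otimes N})$ satisfies
\[
\|\alpha_t(U)-U\|_\tau\le5R\eta,\quad\tau(1-U^*U)\le3R\eta,\quad|\tau(U^j)|\le2/R+e^{-R^2/2}
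\]
for $t\in G_0$ and $1\le j\le R$. By convexity, so does every quasitrace.

Let $J\subset\ell^\infty(E)$ be the invariant ideal of sequences with $\sup_\tau\|x_k\|_\tau\to0$. Letting $R\to\infty$, we obtain an invariant unitary in $\ell^\infty(E)/J$ which is Haar distributed under every limit quasitrace. Apply to it orthogonal positive contractions in $C(\T)$ with integrals greater than $(1-\eps)\lambda_l$. Lift these by Lemma~\ref{lem:lift} and take a late coordinate.

(ii) Fix $r>1/\eps$ and nonzero orthogonal $a,b\in\ZZ_+$. Form the tensor power of $E$ indexed by triples $(g,l,l')$ with $g\in G_0^{2r}$ and $l\ne l'$. Let $a_l$ be the elementary tensor with entry $\alpha_g^{-1}(a)$ at each $(g,l,\cdot)$, entry $b$ at each $(g,\cdot,l)$, and $1$ elsewhere. Then $a_l$ is full, and $\alpha_g(a_l)a_{l'}=0$ for every triple. For $\gamma>0$ put
\[
b_{l,j}=\sum_{g\in G_0^j}\alpha_g(a_l),\qquad h_l=\frac1r\sum_{j=1}^rb_{l,j}(b_{l,j}+\gamma)^{-1}.
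\]
The $h_l$ are orthogonal. Since $\alpha_t(b_{l,j})\le b_{l,j+1}$ for $t\in G_0=G_0^{-1}$, operator monotonicity gives $\alpha_t(h_l)\le h_l+1/r$, so $h_l$ is $\eps$-invariant. It also gives $h_l\ge a_l(a_l+\gamma)^{-1}$. As $a_l$ is full, (ii) holds for small $\gamma$.
\end{proof}

\begin{lem}\label{lem:state}
Let $\rho$ be a state of $E\cong E\otimes\ZZ$ of the form $\rho_0\otimes\tau_\ZZ$. For all $n$ and $\eps>0$ there is an $\eps$-invariant order zero map $\phi:M_n\to E$ with $\rho(\phi(1))>1-\eps$.
\end{lem}
\begin{proof}
The action extends to $\mathcal M=(\bigoplus_g\pi_\rho\circ\alpha_g)(E)''$. This is a countable direct sum of central summands of $\pi_\rho(E)''$, so it absorbs the hyperfinite II$_1$ factor $\mathcal R$. By \cite[Theorems~A and~C]{SW}, for any action of a countable amenable group on an $\mathcal R$-absorbing von Neumann algebra with separable predual, $\mathcal R$ embeds unitally in the fixed points of the Ocneanu ultrapower $\mathcal M^\omega$. By Kaplansky's density theorem, $\mathcal M^\omega$ is an equivariant quotient of an invariant subalgebra of $\ell^\infty(E)$. Lift an invariant unital copy of $M_n$ by Lemma~\ref{lem:lift}. The coordinates $\phi_k$ of the lift satisfy $\lim_\omega\rho(\phi_k(1))=1$.
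\end{proof}

\begin{lem}\label{lem:large}
For each $n$ there are an order zero map $\phi:M_n\to(E_\infty)^G$ and $v\in E_\infty$ such that $v^*v=1-\phi(1)$ and $\phi(e_{11})v=v$.
\end{lem}
\begin{proof}
Fix $0<\eps<1/2$, and let $\OO$ be the set of $\eps$-invariant order zero maps $M_n\to E$. If $\phi_1,\dots,\phi_L\in\OO$, and the $h_l$ come from Lemma~\ref{lem:select} with tolerance $\eps/L$, then $\sum_l\phi_l\otimes h_l$ is a $2\eps$-invariant order zero map into $E\otimes E$. We use this twice.

Given $\tau\in\QT(E)$, identify $E$ with $E^{\otimes\infty}$, and apply Lemma~\ref{lem:clt}(i) to the restrictions of $\tau$ to obtain a trace $\sigma$. Lemma~\ref{lem:state} applies to every trace, so some $\phi\in\OO$ has $\sigma(\phi(1))>1-\eps$. One of its copies $\phi^{(i)}\in\OO$ then has $\tau(\phi^{(i)}(1))>1-\eps$. By compactness of $\QT(E)$ and Hahn--Banach separation, there are $\phi_l\in\OO$ and weights $\lambda_l$ with $\sum_l\lambda_l\tau(\phi_l(1))>1-\eps$ for all $\tau$. Lemma~\ref{lem:select}(i) and \eqref{eq:product} now give a $2\eps$-invariant map $\phi'$ with $\tau(\phi'(1))\ge(1-\eps)^2$ for all extremal quasitraces, and hence for all quasitraces.

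Every nonzero quotient of $E$ carries a state as in Lemma~\ref{lem:state}. By compactness of the spectrum, there are $\phi_1,\dots,\phi_L\in\OO$ with $\max_l\|\pi(\phi_l(1))\|>1/2$ for all nonzero $\pi$. An irreducible representation $\pi$ of $E\otimes E$ restricts to commuting factor representations, so $\|\pi(a\otimes b)\|=\|\pi(a\otimes1)\|\|\pi(1\otimes b)\|$. Thus Lemma~\ref{lem:select}(ii) gives a $2\eps$-invariant map $\phi''$ with $\|\pi(\phi''(1))\|\ge1/4$ for all nonzero $\pi$.

Let $\eps\to0$, place the two sequences of maps in different tensor factors, and form their join $(\psi_k):M_n\to\ell^\infty(E)$. It is asymptotically invariant. Put $a_k=(1-4\psi_k(1))_+$ and $b_k=(\psi_k(e_{11})-1/8)_+$. Then $b_k$ is full, and $d_\tau(a_k)\to0$ and $d_\tau(b_k)\to1/n$ uniformly in $\tau$. So eventually $a_k\precsim b_k$. Let $\phi_k$ be obtained by applying $t\mapsto\min(8t,1)$ to $\psi_k$. Then $1-\phi_k(1)=2(a_k-1/2)_+$ and $\phi_k(e_{11})b_k=b_k$, so \eqref{eq:cuntz} provides the coordinates of $v$.
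\end{proof}

The element $v$ need not be invariant. The next lemma averages it; this plays the part of equivariant property (SI) \cite{Sz} in the simple case.

\begin{lem}\label{lem:nochar}
There is a unital homomorphism $\ZZ\to(E_\infty)^G$.
\end{lem}
\begin{proof}
Fix $\eps>0$, choose $S$ as in \eqref{eq:S}, and put $m=4|S|$ and $N=2m^3$. Let $P(z)=\sum_{p=1}^mc_pz^p$, where $c_p=\frac2m(1-\frac p{m+1})$. Then $P(1)=1$, and positivity of the Fej\'er kernel gives $\Re P\ge-1/m$ on $\T$. By unitary dilation, $\Re P(x)\ge-1/m$ for every contraction $x$.

Number the words of length $1,\dots,m$ in $\{1,\dots,N\}$, and let $n$ be even and at least the number of these words. Take $\phi$ and $v$ from Lemma~\ref{lem:large}, put $e=1-\phi(1)$, and work in $(E^{\otimes N})_\infty$. Let $\psi_0$ be the join of the $\phi^{(i)}$. By \eqref{eq:cuntz}, for small $\delta$ there are invariant $r_i$ with $r_i^*r_i=2(\phi^{(i)}(e_{11})-1/2)_+$ and $\psi(e_{11})r_i=r_i$, where $\psi$ is obtained by applying $t\mapsto\min(t/\delta,1)$ to $\psi_0$. Note that $r_i^*r_i\alpha_g(v)^{(i)}=\alpha_g(v)^{(i)}$ for all $g$. On the support of $1-\psi(1)$ we have $\bar e\ge\prod_ie^{(i)}\ge1-\delta$, so we may assume that
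\begin{equation}\label{eq:small}
\|(1-\psi(1))(1-P(\bar e))^{1/2}\|\le\eps.
\end{equation}
Writing $(i_1,\dots,i_p)$ for the $j$th word, put
\[
x=\sum_j(c_pN^{-p})^{1/2}\,\psi(e_{j1})r_{i_1}v^{(i_1)}\cdots v^{(i_p)}.
\]
Then $\psi(1)x=x$. Cross terms between different words vanish in $\alpha_g(x)^*\alpha_h(x)$, and in particular $\|x\|\le1$. The proportion of words of a given length having a repeated letter is at most $m^2/N$, so
\[
\big\|\alpha_g(x)^*\alpha_h(x)-P\big(\overline{\alpha_g(v)^*\alpha_h(v)}\big)\big\|\le2m^2/N=1/m.
\]
Hence $X=|S|^{-1/2}\sum_{g\in S}\alpha_g(x)$ is $\eps$-invariant and satisfies $X^*X\ge P(\bar e)-1/2$.

The column $T$ with entries $X$ and $(1-P(\bar e))^{1/2}$ is therefore $\eps$-invariant, and $T^*T\ge1/2$. Let $w_1,w_2$ be the entries of $T(1+T^*T)^{-1/2}$. This transform does not increase distances: apply the resolvent identity and the formula
\[
t(1+t^2)^{-1/2}=\frac2\pi\int_0^\infty\Re\big(t+i\sqrt{1+s^2}\big)^{-1}\,ds
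\]
to self-adjoint dilations. So the $w_i$ are $\eps$-invariant contractions with $w_1^*w_1+w_2^*w_2\ge1/3$, and $\|(1-\psi(1))w_i\|\le\eps$ by \eqref{eq:small}.

Restrict $\psi$ to a unital copy of $M_2$. A diagonal argument gives an order zero map $\theta:M_2\to(E_\infty)^G$ and $w_1,w_2\in(E_\infty)^G$ with $\theta(1)w_i=w_i$ and $w_1^*w_1+w_2^*w_2\ge1/3$. They generate a unital algebra $D'$ without characters. Since $D'^{\otimes\infty}$ maps unitally into $((E^{\otimes\infty})_\infty)^G$, the result follows from Theorem~\ref{thm:OA}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
The $z_i$ need not commute with $f$, so we first construct a cut-off which does commute with suitable square-zero elements. Fix $0<\gamma<1/2$. Choose continuous $[0,1]$-valued functions $\kappa$ and $\beta$ such that $\kappa=1$ on $[0,\gamma]$, $\kappa=0$ on $[2\gamma,1]$, $\beta=1$ on $[1,2]$, and $\beta=0$ off $(0,3)$. For $J\ge2$, index the factors of $D^{\otimes2J}$ by pairs $r=(j,\nu)\in\{1,\dots,J\}\times\{0,1\}$. In the commutative algebra generated by $1$ and the $f^{(r)}$, put
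\begin{gather*}
t_r=j\kappa(f^{(r)}),\qquad t=\max_rt_r,\qquad p=\Big(1-\frac t{J-1}\Big)_+,\\
b_r=\beta\big(j-\max_{r'\ne r}t_{r'}\big).
\end{gather*}
Then $b_r$ commutes with the $r$th factor, and $j-3<t\le j$ wherever $b_r\ne0$. So if we fix $i$, $\nu$ and the residue of $j$ modulo $3$, the sum of the $z_i^{(r)}b_r$ is an orthogonal one. We obtain $6m$ square-zero contractions $x_l$ satisfying $\|[x_l,p]\|\le3/(J-1)$ and $\sum_lx_l^*x_l\ge\sum_rb_r^2f^{(r)}$.

Consider a point of the spectrum at which $p>0$, and choose $j\le J$ with $j-t\in[1,2]$ there. For both $r=(j,0)$ and $r=(j,1)$ we have $t_r<j$, so $f^{(r)}>\gamma$. For at least one of them, omitting $t_r$ does not change the maximum $t$, so $b_r=1$. Thus $\sum_rb_r^2f^{(r)}\ge\gamma$ wherever $p>0$.

Now pass to $\prod_JD^{\otimes2J}/\bigoplus_JD^{\otimes2J}$. There $p$ is invariant, and is central in the unital algebra generated by $p$ and the $\alpha_g(x_l)$. Let $D_1$ be the quotient of that algebra by the annihilator of $p$. Then $\sum_lx_l^*x_l\ge\gamma$ in $D_1$, so $D_1$ has no characters. By Lemma~\ref{lem:nochar} and the Choi--Effros theorem, there are asymptotically multiplicative, asymptotically invariant, unital completely positive maps from $\ZZ$ to finite tensor powers $D_1^{\otimes N}$ (trivially so if $D_1=0$). Compose them with the equivariant order zero maps $x\mapsto xp^{\otimes N}$, lift, and take late coordinates. This gives asymptotically order zero, asymptotically invariant maps $\zeta$ into tensor powers of $D$ with $\|\zeta(1)-p^{\otimes N}\|\to0$. Wherever $p^{\otimes N}\ne1$, some copy of $f$ is less than $2\gamma$, so $\|(1-p^{\otimes N})f^{\otimes2JN}\|\le2\gamma$. Finally, let $\gamma\to0$.
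\end{proof}

\section{Cells}\label{sec:cells}

The following notation remains in force until the end of Section~\ref{sec:levels}.

\begin{ntn}\label{ntn:standing}
Let $A$ be a separable unital $G$-algebra with $d:=\dn A<\infty$, and let $B:=A\rtimes_\alpha G$. Put $n:=\dc A$ and $m:=12(d+1)^3$. Put $s:=6(n+1)$ if $G=\Z$, and $s:=0$ if $G$ is finite.

The \emph{cell} of a positive contraction $a\in A$ is the compact set $K$ of states $\omega$ which are multiplicative on $\her(a)$ and have $\omega(a)=1$. Each $\omega\in K$ is pure, and $\pi_\omega(a)$ is the rank-one projection onto its cyclic vector. In $A/\bigcap_{\omega\in K}\ker\pi_\omega$, the image of $a$ is a projection with corner $C(K)$. It generates a continuous-trace ideal with spectrum $K$, so $\dim K\le n$.
\end{ntn}

\begin{prop}\label{prp:level}
Fix a finite set $\FF\subset B$, $\eps>0$ and $\ell\ge1$. For $1\le j\le2n+2$, let $\GG_j$ be a finite set of self-adjoint elements of a subhomogeneous subalgebra of $B$. There are positive $f,h,p_1,\dots,p_s\in A$ with sum $1$, square-zero contractions $z_1,\dots,z_m\in A$, finite-dimensional algebras $F_j$, c.p.c.\ maps $\psi_j:B\to F_j$, and $(\GG_j,\eps)$-normalised order zero maps $\phi_j:F_j\to B$ such that:
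\begin{enumerate}
\item $f$, $h$, the $p_i$ and the $z_i$ commute to within $\eps$ with $\FF\cap A$, and $f$ and $h$ are $\eps$-invariant;
\item $f\le\sum_iz_i^*z_i+\eps$;
\item $\|hb-\sum_j\phi_j\psi_j(b)\|<\eps$ for $b\in\FF$; and
\item $h$ and the $\alpha_t(p_i)$ with $|t|\le1/\eps$ commute pairwise to within $\eps$, and $\|p_i\alpha_t(p_i)\|<\eps$ for $\ell<t\le2\ell$.
\end{enumerate}
\end{prop}

To prove this we first find finitely many cells away from which the $z_i$ exist. The approximately central maps used here come from \cite{RT}.

\begin{lem}\label{lem:squarezero}
Fix a finite set $\FF\subset A$ and $\eps>0$. There are a finite union of cells $K$, an element $a_0\in A$ and $\delta>0$ as follows. If $f\in A$ is a positive contraction with $\|[f,a_0]\|<\delta$ and $\omega(f)<\delta$ for all $\omega\in K$, then $f\le\sum_{i=1}^mz_i^*z_i+\eps$ for some square-zero contractions $z_i$ commuting to within $\eps$ with $\FF$.
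\end{lem}
\begin{proof}
Put $\gamma=1/(8d+8)$. Take an approximation $\Phi=\sum_{i=0}^d\Phi_i$ of the identity map, with $\Phi_i=\phi_i\psi_i$, the $\psi_i$ contractive, and $\Phi(1)\ge3/4$. Stinespring's theorem gives
\[
\|\Phi_i(a)-\Phi_i(1)a\|^2\le\|\Phi(a^*a)-\Phi(a^*)a-a^*\Phi(a)+a^*\Phi(1)a\|,
\]
so we may assume that $\Phi_i(a)$ is within $\gamma\eps/2$ of both $\Phi_i(1)a$ and $a\Phi_i(1)$ for $a\in\FF$.

Index the matrix summands by $\beta$. There are isomorphisms $\her(\phi_\beta(1))\cong M_{k(\beta)}\otimes\her(t_\beta)$, where $t_\beta=\phi_\beta(e_{11})$, under which $\phi_\beta(y)=y\otimes t_\beta$. Let $C_i$ be the direct sum of the algebras $\her((t_\beta-\gamma)_+)$ over the summands of colour $i$, and define $\sigma_i(c)=\sum_\beta\psi_\beta(1)\otimes c_\beta$ for $c\in C_i$. Then $\sigma_i(c)=\Phi_i(1)\sum_\beta1\otimes t_\beta^{-1}c_\beta$, and similarly on the other side. So for $\|c\|\le1$ and $a\in\FF$, both $a\sigma_i(c)$ and $\sigma_i(c)a$ are within $\eps/2$ of $\sum_\beta\psi_\beta(a)\otimes c_\beta$.

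Put $c_i=((t_\beta-2\gamma)_+)_\beta\in C_i$. Then $\sum_i\sigma_i(c_i)\ge1/2$, so $a_0:=\sum_i\sigma_i(c_i)^2\ge1/(4d+4)$. Let $K$ be the union of the cells of the elements $e_{jj}\otimes\min((t_\beta-\gamma)_+/\gamma,1)$.

Fix $f$ as in the statement. Let $e_i$ run through an approximate unit of the commutator ideal $J_i$ of $C_i$, and put
\[
a_1=\sum_i\sum_\beta\psi_\beta(1)^2\otimes(c_ie_ic_i)_\beta\le a_0.
\]
For $x\in C_i$, the norm of $(1-e_i)^{1/2}c_ixc_i(1-e_i)^{1/2}$ converges to the supremum of $|\chi(c_ixc_i)|$ over the characters $\chi$ of $C_i$. Applying this to the diagonal entries of the compressions of $f$ gives
\[
\limsup\|f^{1/2}(a_0-a_1)f^{1/2}\|\le\delta\textstyle\sum_\beta k(\beta).
\]
So for late $e_i$, and with errors that vanish with $\delta$, the element $f$ commutes with $a_1$ and
\[
a_1\ge a_1^{1/2}fa_1^{1/2}\approx f^{1/2}a_0f^{1/2}\ge f/(4d+4).
\]

Each $J_i$ has nuclear dimension at most $d$ and no characters. By \cite[Proposition~3.4]{WZ}, it has $(d+1)$-coloured approximations through finite-dimensional algebras without characters. The unit of such an algebra is dominated by $\sum_{l=1}^3v_l^*v_l$ for square-zero partial isometries $v_l$. Applying the square roots of the order zero maps, we find $3(d+1)$ square-zero contractions $y\in J_i$ for which $\sum y^*y$ dominates $c_ie_ic_i$ up to an arbitrarily small error. Then $\sum_i\sum_y\sigma_i(y)^*\sigma_i(y)$ dominates $a_1$ in the same sense. If $\delta$ was small enough, the $\sigma_i(y)$, each repeated $4(d+1)$ times, are as required.
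\end{proof}

Translates of cells can overlap in a non-Hausdorff manner in the spectrum of $A$. Central sequences replace them by a compact metrisable $G$-space.

\begin{lem}\label{lem:space}
Let $K_1,\dots,K_r$ be cells. There are a compact metrisable $G$-space $X$, closed sets $X_i\subset X$ of dimension at most $n$, continuous maps $q_i:X_i\to K_i$, and an equivariant order zero map $\varsigma:C(X)\to A^c$ as follows. If a state $\bar\omega$ of $A_\infty$ is an ultralimit of states in $K_i$, then for some $x\in X_i$,
\[
\bar\omega(\varsigma(c)a)=c(x)\,q_i(x)(a)\quad\text{for all }c\in C(X),\ a\in A.
\]
\end{lem}
\begin{proof}
Evaluation on $K_i$ defines $R_i:A^c\to C(K_i)_\infty$. Central sequences asymptotically commute with the element defining $K_i$, so the cyclic vectors are uniformly asymptotic eigenvectors for them. Hence $R_i$ is a unital homomorphism.

We claim that $R_i$ is surjective. Let $J=\bigcap_{\omega\in K_i}\ker\pi_\omega$, and let $I\subset A/J$ be the ideal with spectrum $K_i$. Each $c\in C(K_i)$ is a central multiplier of $I$. If $e$ is late in a quasicentral approximate unit of $I$, then $ce$ is approximately central in $A/J$, and its values on $K_i$ are uniformly close to $c$. Lift it to $A$ with the same norm, and multiply by $1-e'$ with $e'$ late in a quasicentral approximate unit of $J$. The result is approximately central in $A$ and has the same values. Doing this for each term of a bounded sequence proves the claim.

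The Stone--\v Cech compactification of $\N\times K_i$ has dimension at most $n$. By Marde\v si\'c's factorisation theorem, each separable subalgebra of $C(K_i)_\infty$ therefore lies in a separable one whose spectrum has dimension at most $n$. Enlarging repeatedly, we obtain a separable invariant unital $D\subset A^c$ such that each $R_i(D)$ contains $C(K_i)$ and has spectrum $X_i$ of dimension at most $n$. Let $I_D$ be the commutator ideal of $D$, and write $D/I_D=C(X)$. Then $X_i\subset X$, and we let $q_i$ be dual to $C(K_i)\subset C(X_i)$.

Let $e_j=(e_{j,k})_k$ be an adapted approximate unit of $I_D$, and put $e=(e_{j(k),k})_k$, where $j(k)\to\infty$ sufficiently slowly. Then $e\in A^c$ is invariant, commutes with $D$, acts as a unit on $I_D$, and satisfies $R_i(e)=0$ for all $i$. Define $\varsigma(y+I_D)=(1-e)y$. Given $\bar\omega$, the algebra $A^c$ lies in its multiplicative domain, and we take $x=\bar\omega|_D$.
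\end{proof}

The next lemma deals with long orbits. Its proof follows the method of \cite{KR}.

\begin{lem}\label{lem:markers}
Let $T$ be a homeomorphism of a compact metric space $X$. Let $X'\subset X$ be an invariant set of dimension at most $n$ containing no point of period at most $3\ell$. Then $X'$ is covered by $6(n+1)$ open sets $O\subset X$ satisfying $O\cap T^tO=\emptyset$ for $\ell<t\le2\ell$.
\end{lem}
\begin{proof}
Take a countable invariant base of $X'$ whose boundaries have dimension at most $n-1$. The union of these boundaries has dimension at most $n-1$, and its complement has dimension at most zero. By induction, $X'$ is a union of $n+1$ invariant sets of dimension at most zero. Let $Y$ be one of them.

Call a set \emph{separated} if it is disjoint from its translates by $T,\dots,T^{3\ell}$. Cover $Y$ by relatively clopen separated sets $V_1,V_2,\dots$, and put
\[
W_k=V_k\setminus\bigcup_{j<k,\ |t|\le3\ell}T^tW_j,\qquad W=\bigcup_kW_k.
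\]
Then $W$ is relatively open and separated, and the $T^tW$ with $|t|\le3\ell$ cover $Y$. Disjoint relatively open subsets of $Y$ extend to disjoint open subsets of the metric space $X$, so there are disjoint open $U_t\supset T^tW$ for $0\le t\le3\ell$. Hence $W'=\bigcap_tT^{-t}U_t$ is open and separated, and contains $W$. Cover $[-3\ell,3\ell]$ by six intervals $I$ of length $\ell$, and take the sets $\bigcup_{t\in I}T^tW'$.
\end{proof}

Over a short orbit lie only finitely many states of the cells, and these can be handled directly.

\begin{lem}\label{lem:points}
Let $\FF$ and the $\GG_j$ be as in Proposition~\ref{prp:level}. Let $\eta>0$, and let $\Omega$ be a finite set of states, each lying in a cell. There are an $\eta$-invariant positive contraction $g\in A$, finite-dimensional algebras $F_j$, c.p.c.\ maps $\psi_j:B\to F_j$, and $(\GG_j,\eta)$-normalised order zero maps $\phi_j:F_j\to B$ such that $\omega(g)>1-\eta$ for $\omega\in\Omega$, and
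\[
\|[g,b]\|<\eta,\qquad\|gb-\phi_{2i-1}\psi_{2i-1}(b)-\phi_{2i}\psi_{2i}(b)\|<\eta
\]
for $b\in\FF$ and $1\le i\le n+1$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of translates of the ideals $\ker\pi_\omega$, $\omega\in\Omega$. For $I\in\Sigma$, let $J_I/I$ be the ideal of compact operators in $A/I$. Then $G$ acts on $L=\bigoplus_{I\in\Sigma}J_I/I$, and $A$ acts on $L$ by multipliers. For one $I$ in each orbit, let $1-c_I\in A^c$ be given by an approximate unit of $I$ adapted to the stabiliser of $I$, and put $c_{\alpha_t(I)}=\alpha_t(c_I)$.

For $I\ne I'$ we have $J_I\cap J_{I'}\subset I+I'$, since an irreducible representation which vanishes on $I$ but not on $J_I$ has kernel $I$. Hence $J_Ic_I$ and $J_{I'}c_{I'}$ are orthogonal. So $a+I\mapsto ac_I$ defines an equivariant order zero $A$-bimodule map $L\to A_\infty$. Passing to cones and integrating, we obtain an order zero $B$-bimodule map $\Theta:L\rtimes G\to B_\infty$. Let $e$ be late in an approximate unit of $L$ which is asymptotically invariant and quasicentral for $A$. A late coordinate of $\Theta(e)\in A_\infty$ will be $g$; it is close to $1$ on $\Omega$ because $c_I=1$ modulo $I$.

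By the imprimitivity theorem, $L\rtimes G$ is a finite direct sum of algebras $C(Y,\KK(H))$ in which $Y$ is a point or a circle. We treat each summand separately. On it, $B$ acts through a $*$-strongly continuous family of representations $\Pi_y$. Every representation of a separable subhomogeneous algebra is approximately unitarily equivalent to a direct sum of finite-dimensional ones \cite{Vo}, and so is quasidiagonal. Thus for each $y$ and $j$ there is a finite-rank projection $P_{y,j}$ which almost commutes with $\Pi_y(\GG_j)$ and almost fixes $e(y)^{1/2}$. For $y'$ near $y$ we then have, as accurately as we please,
\[
\Pi_{y'}(x)P_{y,j}\approx P_{y,j}\Pi_y(x)P_{y,j},\qquad(e^{1/2}be^{1/2})(y')\approx P_{y,j}(e^{1/2}be^{1/2})(y)P_{y,j}
\]
for $x\in\GG_j$ and $b\in\FF$. Take a partition of unity $(\chi_l)$ subordinate to such neighbourhoods of points $y_l$, consisting of two families of functions with disjoint supports. Using the first family for odd $j$ and the second for even $j$, define
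\[
\psi_j(b)=\big(P_{y_l,j}(e^{1/2}be^{1/2})(y_l)P_{y_l,j}\big)_l,\qquad\phi^0_j((w_l)_l)=\sum_l\chi_l\otimes w_l.
\]
Lift the order zero maps $\Theta\phi_j^0$ and take a late coordinate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:level}]
Apply Lemma~\ref{lem:squarezero} to $\FF\cap A$ to obtain $K=\bigcup_iK_i$, $a_0$ and $\delta$, and add $a_0$ to $\FF$. It suffices to construct everything but the $z_i$, with $\|[f,a_0]\|<\delta$ and $\omega(f)<\delta$ on $K$. Fix $0<\eta<\min(\eps,\delta,1)/(4n+4)$. Apply Lemma~\ref{lem:space}, and put $X_K=\bigcup_iX_i$. Then $\dim GX_K\le n$ by the countable sum theorem.

If $G=\Z$, let $X_{\rm per}$ be the set of points of $GX_K$ of period at most $3\ell$; if $G$ is finite, let $X_{\rm per}=GX_K$. This set is compact. Its orbit map is open and finite-to-one, so $\dim(X_{\rm per}/G)\le n$. For each orbit $o\subset X_{\rm per}$, apply Lemma~\ref{lem:points} to $\Omega=\bigcup_iq_i(o\cap X_i)$ to obtain $g_o$, $\psi_{o,j}$ and $\phi_{o,j}$. The closed set
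\[
N_o=\bigcup_i\{x\in X_i:q_i(x)(g_o)\le1-\eta\}
\]
misses $o$. So there is a finite partition of unity $(c_\lambda)$ on $X_{\rm per}$ by invariant functions, indexed by $I_1\sqcup\dots\sqcup I_{n+1}$, such that the supports are disjoint within each $I_i$ and the support of $c_\lambda$ misses some $N_{o(\lambda)}$.

Fix $\gamma>0$. Extend the $c_\lambda$ to positive functions on $X$ with the same support properties and with sum at most $1$. Multiplying by $1-e$, where $e$ is late in an adapted approximate unit of $C_0(X\setminus X_{\rm per})$, we may assume that each $c_\lambda$ is $\gamma$-invariant. Put $c=\sum_\lambda c_\lambda$.

If $G$ is finite, put $p'=0$. If $G=\Z$, cover $GX_K\setminus X_{\rm per}$ by sets $O_1,\dots,O_s$ as in Lemma~\ref{lem:markers}. The open set $U=\{c>1-\eta\}\cup\bigcup_iO_i$ contains $GX_K$. Choose $\beta_0:X\to[0,1]$ equal to $1$ on $X_K$, whose translates by $|t|\le1/\gamma$ are supported in $U$. Then $\beta=\max_t(1-\gamma|t|)_+\alpha_t(\beta_0)$ is $\gamma$-invariant. The function $p'=(1-\eta-c)_+\beta$ is supported in $\bigcup_iO_i$, so it is a sum of positive functions $p_i'$ supported in $O_i$. In both cases $c+p'\le1$, and $c+p'\ge1-\eta$ on $X_K$.

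In $A_\infty$, put
\[
h=\sum_\lambda\varsigma(c_\lambda)g_{o(\lambda)},\qquad p_i=\varsigma(p_i'),\qquad f=1-h-\sum_ip_i\ge0.
\]
These satisfy (iv) exactly. For $\bar\omega$ as in Lemma~\ref{lem:space}, the support condition on the $c_\lambda$ gives $\bar\omega(f)\le2\eta$. For $j\in\{2i-1,2i\}$, put
\[
\psi_j=\bigoplus_{\lambda\in I_i}\psi_{o(\lambda),j},\qquad\phi_j((y_\lambda)_\lambda)=\sum_{\lambda\in I_i}\varsigma(c_\lambda)^{1/2}\phi_{o(\lambda),j}(y_\lambda)\varsigma(c_\lambda)^{1/2}.
\]
Now let $\gamma\to0$, keeping the index set and the data from Lemma~\ref{lem:points} fixed. The $\varsigma(c_\lambda)$ commute with $A$, asymptotically commute with $B$, and are orthogonal within each $I_i$. So the $\phi_j$ are asymptotically order zero, on fixed domains. For the same reason the errors in (i) and (iii), and in the normalisation of $\phi_j$, are at most $(n+1)\eta+o(1)$. Take $\gamma$ small, take late coordinates of positive lifts of $f,h,p_i$ with sum $1$, and perturb the corresponding coordinates of the $\phi_j$ to order zero maps.
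\end{proof}

\section{Combining the approximations}\label{sec:levels}

Theorem~\ref{thm:powers} requires many commuting applications of Proposition~\ref{prp:level}. The point of the next result is that the numbers $4n+4$ and $s$ do not depend on how many we make. Fix $\mu=e^{i\vartheta}\in\T$ of infinite order.

\begin{prop}\label{prp:levels}
Let $D$ be the universal unital $G$-algebra generated by an invariant positive contraction $f$ and the translates of square-zero contractions $z_1,\dots,z_m$, subject to $f\le\sum_iz_i^*z_i$. For all $M,\ell\ge1$ there are a unital equivariant homomorphism $\Upsilon:D^{\otimes M}\to A^c$, a positive $h\in(A^c)^G\subset B^c$ having $4n+4$ colours, and normal $x_1,\dots,x_s\in A^c$ such that
\[
\Upsilon(f^{\otimes M})+h+\sum_i|x_i|=1\qquad\text{and}\qquad\|\alpha_1(x_i)-\mu x_i\|\le3/\ell.
\]
\end{prop}
\begin{proof}
Choose increasing finite sets $\FF_k$ whose union is dense in the unit ball of $B$ and meets the unit ball of $A$ densely. Put $\ell_r=5^{r-1}\ell$.

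For each $k$ we carry out $M$ steps. We maintain complexes $Q_j$, unital homomorphisms $\iota_j:Q_j\to B$ and completely positive maps $\Psi_j:B\to Q_j$ for $1\le j\le2n+2$, beginning with $Q_j=\mathbb C$ and $\Psi_j=0$. At step $r$, apply Lemma~\ref{lem:attach} to $\iota_j$, $\Psi_j(\FF_k)$ and $1/k$, to obtain sets $\GG_j$ and a common $\delta\le1/k$. Put $v=f_1^{1/2}\cdots f_{r-1}^{1/2}$. Let $\FF$ consist of $\FF_k$, $v^*\FF_kv$, and the translates by $G_0^k$ of all elements of $A$ produced at earlier steps. Proposition~\ref{prp:level}, applied to $\FF$, $\delta$, $\ell_r$ and the $\GG_j$, produces elements $f_r,h_r,p_{r,i},z_{r,i}$ and maps $\psi_j,\phi_j$. Lemma~\ref{lem:attach} then gives $Q_j'$, $\iota_j'$ and $\phi_j'$, and we replace $(Q_j,\iota_j,\Psi_j)$ by
\[
\big(Q_j',\ \iota_j',\ \Psi_j+\phi_j'\psi_j(v^*\,\cdot\,v)\big).
\]
For $b\in\FF_k$, this adds $h_rv^*bv$ to $\sum_j\iota_j\Psi_j(b)$, with error at most $(4n+5)/k$.

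Letting $k$ vary gives elements $f_r,h_r,p_{r,i},z_{r,i}$ of $A^c$, with $f_r$ and $h_r$ invariant. The invariant algebras they generate for different $r$ commute, and this defines $\Upsilon$. Put
\[
h=\sum_rf_1\cdots f_{r-1}h_r,\qquad q_i=\sum_rf_1\cdots f_{r-1}p_{r,i}.
\]
Then $f_1\cdots f_M+h+\sum_iq_i=1$. The maps $\sum_j\iota_j\Psi_j$ obtained after step $M$ represent multiplication by $h$. Since complexes have nuclear dimension at most one, $h$ has $4n+4$ colours. This completes the proof if $G$ is finite.

Let $G=\Z$. The elements $1$, $f_r$, $h_r$ and $\alpha_t(p_{r,i})$ generate a commutative algebra $C(Y)$, on which $\alpha_1$ is composition with a homeomorphism $T$. Fix $i$, and let $O_r=\{p_{r,i}>0\}$. An \emph{$L$-chain} in $O\subset Y$ is a finite increasing sequence of integers $t$, with gaps at most $L$, such that all $T^ty$ lie in $O$ for some fixed $y$. No two terms of a chain in $O_r$ differ by an amount in $(\ell_r,2\ell_r]$, so $\ell_r$-chains in $O_r$ have diameter at most $\ell_r$.

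We claim that $\ell$-chains in $O_1\cup\dots\cup O_r$ have diameter at most $3\ell_r$; this is the usual union argument for asymptotic dimension \cite{BD}. Assume the claim for $r$, and take an $\ell$-chain in $O_1\cup\dots\cup O_{r+1}$. Its runs outside $O_{r+1}$ have diameter at most $3\ell_r$. So its terms in $O_{r+1}$ form an $\ell_{r+1}$-chain, and its diameter is at most $\ell_{r+1}+8\ell_r\le3\ell_{r+1}$.

Put $\tilde q_i=\ell^{-1}\sum_{t=0}^{\ell-1}\alpha_t(q_i)$. Then $\tilde q_i$ is $(1/\ell)$-invariant, and $\sum_i\tilde q_i=\sum_iq_i$ because the latter is invariant. Let $Y_0=\{\tilde q_i\ge1/\ell\}$ and $Y_j=\bigcap_{t=0}^jT^{-t}Y_0$. By the claim, $Y_j$ is empty for large $j$. We construct by downward induction a continuous $\xi:Y_j\to\R$ such that $\xi(Ty)=\xi(y)+1$ for $y\in Y_{j+1}$. Given such a function on $Y_{j+1}$, this formula defines it on $TY_{j+1}\subset Y_j$. The two definitions agree on $Y_{j+1}\cap TY_{j+1}=TY_{j+2}$, and Tietze's theorem extends $\xi$ to $Y_j$. Having reached $Y_0$, extend $\xi$ to $Y$ and put $x_i=\tilde q_ie^{i\vartheta\xi}$. Then $|x_i(Ty)-\mu x_i(y)|$ is at most $1/\ell$ on $Y_1$, and at most $3/\ell$ elsewhere.
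\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Unitisation changes neither $\dn A$ nor $\dc A$, and $A\rtimes G$ is an ideal in the crossed product of the unitisation. So we may adopt Notation~\ref{ntn:standing}. The algebra $B$ is nuclear because $A$ is nuclear and $G$ is amenable.

Apply Theorem~\ref{thm:powers} to the algebra $D$ of Proposition~\ref{prp:levels} to obtain maps $\zeta_k$. Apply Proposition~\ref{prp:levels} with $M=M_k$ and $\ell=k$, and take c.p.c.\ lifts of the maps $\Upsilon\zeta_k$. A diagonal argument, applied also to the coloured maps representing $h$, gives positive $f,h\in(A^c)^G$, normal $x_i\in A^c$, and an order zero map $\zeta:\ZZ\to(A^c)^G$ such that $h$ has $4n+4$ colours and
\[
f+h+\sum_{i=1}^s|x_i|=1,\qquad\alpha_1(x_i)=\mu x_i,\qquad\zeta(1)f=f.
\]
The map $b\otimes z\mapsto b\zeta(z)$ has order zero. By Theorem~\ref{thm:OA}(i), $\zeta(1)$ has $2$ colours.

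Suppose that $G=\Z$, and let it act on $C(\T)$ through rotation by $\mu$. Functional calculus for $x_i$ in polar coordinates gives an equivariant homomorphism $C_0((0,1])\otimes C(\T)\otimes A\to A_\infty$. It integrates to an order zero map $(C(\T)\otimes A)\rtimes\Z\to B_\infty$ taking $b\in B$ to $|x_i|b$. Irrational rotations have finite Rokhlin dimension. So the crossed-product estimate of \cite[Sections~4 and~6]{HWZ} shows that $\dn((C(\T)\otimes A)\rtimes\Z)<C_0(d+1)$ for a universal integer $C_0$. Hence $|x_i|$ has $C_0(d+1)$ colours.

Lemma~\ref{lem:glue}, with $g_1=1-f$ and $g_2=\zeta(1)$, now gives
\[
\dn B\le2\big(4n+4+sC_0(d+1)+2\big).
\]
For finite $G$ we have $s=0$, which gives (ii). For $G=\Z$ we have $s=6(n+1)$ and $n\le d$, which gives (i).
\end{proof}

\section{Coactions and coverings}\label{sec:coactions}

We now allow $G$ to be a more general discrete group.

\begin{thm}\label{thm:hirsch}
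For all $d,h\in\N$ there is $N(d,h)\in\N$ with the following properties. Let $G$ be a countable elementary amenable group of Hirsch length at most $h$.
\begin{enumerate}
\item If $A$ is separable and $\dn A\le d$, then every twisted crossed product of $A$ by $G$ has nuclear dimension at most $N(d,h)$. In particular, every twisted group $C^*$-algebra of $G$ has finite nuclear dimension.
\item If $\delta$ is a coaction of $G$ on a separable $C^*$-algebra $B$, and $\dn B^\delta\le d$, then $\dn B\le N(8d+12,h)$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) By \cite{PR}, twisted crossed products are stably isomorphic to untwisted ones, and decompose over normal subgroups as iterated twisted crossed products. So Theorem~\ref{thm:main} gives one bound for all finite groups, and one for each $\Z^r$. By taking direct limits, the same bounds hold for countable locally finite groups and for torsion-free abelian groups of rank $r$. By \cite{HL,We}, $G$ has a subnormal series whose first factor is locally finite, whose last factor is finite, and whose other factors are torsion-free abelian of total rank at most $h$. Apply the bounds in succession.

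(ii) Let $B_1=B\times_\delta G$. The canonical projections $j_G(1_{\{g\}})\in M(B_1)$ sum strictly to $1$, and each cuts out a corner isomorphic to $B^\delta$. So $B_1$ is the closed sum of countably many ideals, each stably isomorphic to $B^\delta$. A finite sum $J$ of these ideals is an iterated extension of their quotients. Hence $\dn J<\infty$ and $\dc J\le d$. Theorem~\ref{thm:main}(ii), for the trivial group, gives $\dn J\le8d+12$, and so $\dn B_1\le8d+12$. Since $G$ is amenable, Katayama duality \cite{Kt} gives $B\otimes\KK(\ell^2(G))\cong B_1\rtimes G$, and (i) applies.
\end{proof}

\begin{cor}\label{cor:pimsner}
Let $X$ be a countably generated correspondence over a separable $C^*$-algebra $A$ of finite nuclear dimension. Then the Toeplitz algebra and the Cuntz--Pimsner algebra of $X$ have finite nuclear dimension, bounded in terms of $\dn A$ alone.
\end{cor}
\begin{proof}
The fixed-point algebra for the gauge action on the Toeplitz algebra is a direct limit of finite iterated extensions of the algebras $\KK(X^{\otimes j})$ \cite[Section~5]{Ka}. Each of these is stably isomorphic to an ideal of $A$. As in the preceding proof, the fixed-point algebra has nuclear dimension at most $8\dn A+12$. Apply Theorem~\ref{thm:hirsch}(ii) with $G=\Z$, and pass to the quotient.
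\end{proof}

\begin{example}
Let $\Lambda$ be a row-finite $k$-graph with no sources. The gauge action is a coaction of $\Z^k$ on $C^*(\Lambda)$ with AF fixed-point algebra \cite{KP}, so $\dn C^*(\Lambda)\le N(12,k)$.

Now let $\Lambda_n=\Lambda\times_{c_n}G_n$ be a tower of finite coverings as in \cite[Notation~4.1]{PQS}, and let $\delta$ be the associated coaction of $\varprojlim G_n$. By \cite[Theorem~3.1, Lemma~4.4 and Proposition~6.1]{PQS},
\[
C^*(\varprojlim\Lambda_n)\cong C^*(\Lambda)\times_\delta\varprojlim G_n\cong\varinjlim C^*(\Lambda_n).
\]
So this algebra also has nuclear dimension at most $N(12,k)$, whatever the groups and cocycles may be.
\end{example}

\begin{rmk}
We have not tried to optimise the constants. Some dependence on both $d$ and $h$ is necessary, since the trivial action of $\Z^h$ on $C([0,1]^d)$ has a crossed product of nuclear dimension $d+h$.
\end{rmk}

\end{document}
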